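\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\NN}{\mathcal N}
\newcommand{\I}{\mathcal I}
\newcommand{\p}{\mathbf p}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}

\title[Continuous densities for self-similar measures]{Continuous densities for non-homogeneous self-similar measures}
\author{Claude}
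\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix distinct translations on the real line. We show that, for almost every vector of contraction ratios $(\lam_i)$, all self-similar measures with weights $p_i<\lam_i$ have H\"older continuous densities. This range is sharp up to its boundary. In the whole super-critical region, the density is an increasing limit of H\"older functions. This strengthens the absolute continuity theorem of Saglietti, Shmerkin and Solomyak. The main step is a bound for the distribution of cylinders at scales exponentially smaller than their length, which we obtain from an incidence estimate.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Non-homogeneous self-similar measures}

Let $\lam\in(0,1)^k$ and $t\in\R^k$, and let $\p$ be a probability vector with positive entries. The self-similar measure $\nu=\nu^{\p}_{\lam,t}$ is the probability measure determined by
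\[
\nu=\sum_{i=1}^k p_i\,g_i\nu,\qquad g_i(x)=\lam_ix+t_i.
\]
Its similarity dimension is $s(\lam,\p)=H(\p)/\chi$, where $H(\p)=-\sum p_i\log p_i$ and $\chi=-\sum p_i\log\lam_i$. Logarithms are to base $2$. The measure is singular when $s(\lam,\p)<1$, and we ask how regular it typically is when $s(\lam,\p)>1$.

The unbiased Bernoulli convolution, for which $k=2$ and the two ratios are equal, has an $L^2$ density for almost every ratio in $(1/2,1)$, by Solomyak \cite{So95}. Shmerkin \cite{Sh14,Sh19}, building on Hochman \cite{Ho}, reduced the exceptional set to dimension zero and obtained densities in $L^q$ for all finite $q$. These results give continuity for typical ratios above $2^{-1/2}$, because the measure is then a convolution of two $L^2$ functions.

There is no such factorization when the ratios differ. Neunh\"auserer \cite{Ne} and Ngai and Wang \cite{NW} treated a part of the parameter space by transversality. Saglietti, Shmerkin and Solomyak \cite[Theorem 1.1]{SSS} then proved that, for fixed $\p$ and fixed distinct translations, $\nu$ is absolutely continuous for almost every $\lam$ with $s(\lam,\p)>1$. Their theorem says nothing further about the density. Their method was extended to families with varying translations in \cite{KO} and to the plane in \cite{SS}. Weights depending on the parameter were handled under transversality in \cite{BSSS}.

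More recently, Kittle and Kogler constructed explicit absolutely continuous examples \cite{KK1}, and showed that every absolutely continuous self-similar measure has a density in $L^q$ for some $q>1$ \cite{KK3}. The dimension of $\nu$ is now known for all parameters \cite{OA,KK2}, and integrability thresholds for algebraic Bernoulli convolutions are studied in \cite{Alg}. B\'ar\'any and Rams \cite{BR} obtained H\"older densities for systems perturbed by infinitely many independent random variables. None of these results gives continuity throughout the expected range for deterministic non-homogeneous systems. We prove the following.

\begin{theorem}\label{thm:main}
Let $k\ge2$, and let $t_1,\dots,t_k$ be distinct real numbers. There is a Lebesgue null set $E\subset(0,1)^k$ such that the following hold for all $\lam\in(0,1)^k\setminus E$ and all $\p$.
\begin{enumerate}
\item[(i)] If $s(\lam,\p)>1$, there are $\gamma>0$ and functions $0\le f_1\le f_2\le\cdots$ in $C^\gamma(\R)$ such that $\nu^{\p}_{\lam,t}$ has density $\lim_jf_j$.
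\item[(ii)] If $p_i<\lam_i$ for all $i$, then $\nu^{\p}_{\lam,t}$ has a density in $C^\gamma(\R)$ for some $\gamma>0$.
\end{enumerate}
\end{theorem}

Part (i) contains the theorem of \cite{SSS}, with an exceptional set independent of $\p$. It also shows that the density is lower semicontinuous, and hence locally bounded away from zero on an open set of full $\nu$-measure.

The range in (ii) is sharp up to its boundary. Indeed, $g_i^n(\operatorname{supp}\nu)$ has diameter $O(\lam_i^n)$ and mass at least $p_i^n$, so there is no bounded density if $p_i>\lam_i$. When $k=2$ this set contains an endpoint of the support, so $p_i=\lam_i$ also rules out continuity. In the unbiased two-map family of \cite{NW}, therefore, for almost all $(\lam_1,\lam_2)$ there is a continuous density if and only if both ratios exceed $1/2$. Since $E$ does not depend on $\p$, part (ii) also applies to the natural weights $p_i=\lam_i^d$, for almost every $\lam$ with $\sum\lam_i>1$.

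We do not determine the optimal $\gamma$ or the dimension of $E$. For $k\ge3$ we leave open the boundary case $\max_ip_i/\lam_i=1$.

\subsection{Outline of proof}

Consider part (ii), and write $g_u(x)=\lam_ux+\pi_u$ for the composition along a word $u$. Grouping the words of a given scale by their ratio $\varrho$ expresses $\nu$ as a sum of polynomially many convolutions $\mu_\varrho*(\varrho\cdot\nu)$. Here $\mu_\varrho=\sum p_u\delta_{\pi_u}$, and $\varrho\cdot\nu$ is a scaled copy of $\nu$. By \cite{Sh19}, $\mu_\varrho$ has nearly bounded density at resolution $\varrho$. Our main estimate, Corollary \ref{cor:fine}, says that this persists at resolution $2^{-L}\varrho$, with a loss of only $2^{\alpha L}$, where $\alpha>0$ is arbitrary and $L$ is a small multiple of $\log(1/\varrho)$. One application of it turns power Fourier decay \cite{So21} into smoothness in $L^1$. A second turns smoothness in $L^1$ into smoothness in $L^\infty$.

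To prove the estimate, we move $\lam$ along a ray with parameter $z$, and count the points $(z,x)$ at which $\mu_\varrho$ is too concentrated. Removing a short prefix from the words produces exponentially many such points above each bad $z$. We show that removing further prefixes hardly reduces their average number per parameter, although the resolution becomes coarser. Eventually there are more points than there is room for.

Locally, removing a prefix $v$ projects the $(z,x)$-plane along lines of slope $d\pi_v/dz$. We show that these slopes branch at most scales, so that convolution with their distribution flattens sparse sets. This is what prevents the projections from merging many points.

Several of the ingredients come from earlier work. Finite-order transversality is used as in \cite{Ho}. Flattening is derived from Shmerkin's inverse theorem, in the spirit of Rossi and Shmerkin \cite{RS}. The incidence estimate is a multiscale form of Kaufman's $L^2$ argument \cite{Ka}; see \cite{GSW,Or,Wu} for related incidence and projection theorems. Reserving some digits for Fourier decay comes from \cite{Sh14}, and conditioning on the contraction ratios of blocks is taken from \cite{SSS}.

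Section \ref{sec:not} fixes notation and states the results that we quote. Sections \ref{sec:tan} and \ref{sec:flat} concern the slopes, and Section \ref{sec:inc} contains the incidence estimate. The main estimate is proved in Section \ref{sec:fine}, and Theorem \ref{thm:main} in Section \ref{sec:end}.

\section{Notation and preliminaries}\label{sec:not}

\subsection{Reduction to a ray}

For fixed $\gamma,M,\eps$, consider the pairs $(\lam,\p)$ admitting a function $f\ge0$ with $\|f\|_{C^\gamma}\le M$, $f\,dx\le\nu$ and $\int f\ge1-\eps$. They form a closed set, by the Arzel\`a--Ascoli theorem. Hence the pairs for which Theorem \ref{thm:main} fails form a Borel set, whose projection to $(0,1)^k$ is Lebesgue measurable. By polar coordinates, it suffices to fix $\mathbf a\in(0,1]^k$ with largest entry $1$, and to prove the theorem for $\lam=z\mathbf a$ and almost all $z\in(0,1)$.

We also fix a compact interval $J\subset(0,1)$, an integer $r\ge2$ and a number $\eta\in(0,1)$. From now on $z\in J$, and all probability vectors have entries at least $\eta$. Only countably many choices of $J,r,\eta$ will be needed. Constants may depend on these data, and $A\asymp B$ means that $A/B$ is bounded above and below by positive constants. After rescaling, $|t_i|\le(1-\max J)/2$. Then $[-\frac12,\frac12]$ and $[-1,1]$ are mapped into themselves by all the $g_i$.

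Our alphabet will be $\Gamma=\{1,\dots,k\}^r$, and a \emph{word} is a finite word over $\Gamma$. Subwords are always consecutive. For a word $u$, let $|u|$ be its length, $p_u$ its probability and $g_u(x)=\lam_ux+\pi_u$ its map. Put
\[
I_u=g_u([-1,1]),\qquad w_u=p_u/\lam_u,\qquad w(A)=\sum_{u\in A}w_u.
\]
We call $w(A)$ the \emph{weight} of the set of words $A$. All of these depend on $z$, and derivatives are taken in $z$. The function $\lam_u$ is a monomial, and only polynomially many in $n$ such monomials occur with $|u|\le n$. We have
\begin{equation}\label{eq:der}
\pi_{uv}=\pi_u+\lam_u\pi_v,\qquad \pi_u^{(i)}=O_i(1),\qquad (\lam_u^{\pm1})^{(i)}=O_i\bigl((1+|u|)^i\lam_u^{\pm1}\bigr).
\end{equation}
For real $n\ge0$, let $\W_n=\W_n(z)$ consist of the words with $\lam_u\le2^{-n}$ that have no proper prefix with this property. For them $\lam_u\asymp2^{-n}$. Fix an integer $C_*\ge1$ such that $\lam_u\ge2^{-2n}$ implies $|u|\le C_*n$.

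\begin{lemma}\label{lem:sep}
There are $N_0,C_0\ge2$ and $c_0>0$ with the following properties.
\begin{enumerate}
\item[(i)] If $u,v$ have different first letters, then $\max_{0\le i\le N_0}|\pi_u^{(i)}-\pi_v^{(i)}|\ge c_0$ on $J$.
\item[(ii)] For $z$ outside a set of measure $O(2^{-n})$, all distinct words $u,v$ with $|u|=|v|\le n$ satisfy $|\pi_u-\pi_v|\ge2^{-C_0n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), $P=\pi_u-\pi_v$ is a power series with bounded coefficients, and one of its first $r$ coefficients is bounded away from zero. Such series form a compact class of holomorphic functions on the unit disc that does not contain $0$. By Jensen's formula, they have at most $N_0$ zeros $z_j$ in the disc of radius $(1+\max J)/2$. Compactness now gives (i). Dividing out the zeros and using Harnack's inequality, we get $|P(z)|\ge c\prod_j|z-z_j|$ on $J$. Thus $\{z\in J:|P(z)|\le\rho\}$ has measure $O(\rho^{1/N_0})$. For (ii), remove the common prefix of $u,v$ and sum this estimate over the $2^{O(n)}$ pairs.
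\end{proof}

In particular, almost every $z$ satisfies the inequality in (ii) for all large $n$. We put $c_*=1/(2C_0C_*)\le1/4$.

\subsection{Tame families}

\begin{definition}
A \emph{family} is a finite set of words closed under taking subwords. A family $\A$ is \emph{$\Delta$-tame} at $(z,\p)$ if
\begin{align}
w_u&\le\Delta\lam_u^\eta\quad\text{for all }u\in\A,\label{eq:T1}\\
w(\{u\in\A:x\in I_u\})&\le\Delta\quad\text{for all }x\in\R.\label{eq:T2}
\end{align}
\end{definition}

In arguments with a parameter $m\to\infty$, we write $A\la B$ for $A\le2^{o(m)}B$, uniformly in the words and points involved. We write $A\approx B$ if $A\la B\la A$. Integrating \eqref{eq:T2} over an interval shows that, if $\Delta\la1$, then
\begin{equation}\label{eq:cell}
w(\{u\in\A:\lam_u\approx2^{-n},\ |\pi_u-x|\la2^{-n}\})\la1.
\end{equation}

\begin{remark}\label{rem:freeze}
If $|u|=O(m)$, then changing $z$ and $\p$ by $O(1/m)$ changes $\lam_u$ and $w_u$ by bounded factors. The probability vectors have a $1/m$-net of polynomial size. So if $\p$ depends on $z$ in a set of measure $\ga1$, we may pass to a subset of measure $\ga1$ and replace $\p$ by a constant vector.
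\end{remark}

\subsection{Quoted results}

The first result follows from \cite[Theorem 6.6 and Lemma 1.7]{Sh19}, since $p_i<\lam_i$ gives $\sum p_i^q\lam_i^{1-q}<1$ for every $q>1$.

\begin{theorem}[Shmerkin]\label{thm:frost}
Suppose that the inequality in Lemma \ref{lem:sep}(ii) holds for all large $n$, and that $p_i<\lam_i$ for all $i$. Then $\nu(B(x,R))=O_{\nu,\eps}(R^{1-\eps})$ for every $\eps\in(0,1)$, uniformly in $x$.
\end{theorem}

\begin{theorem}[{\cite[Theorems 1.2 and 1.3]{SSS}}]\label{thm:model}
Let $\omega=(\omega_n)$ be i.i.d.\ labels from a finite set. Let each label carry finitely many similarities with a common ratio in $(0,1)$, and a probability vector on them. Let $\mu^\omega$ be the law of $\lim f_1\circ\dots\circ f_n(0)$, where the $f_n$ are drawn independently according to $\omega_n$. Suppose that the mean entropy of the probability vector exceeds the mean of minus the logarithm of the ratio. Suppose also that, for some $C$, all large $n$ and all $\omega$, distinct choices of $(f_1,\dots,f_n)$ give values $f_1\circ\dots\circ f_n(0)$ at least $2^{-Cn}$ apart. Then $\mu^\omega$ almost surely has exact dimension $1$.
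\end{theorem}

\begin{theorem}[{\cite[Theorem 1.3]{So21}}]\label{thm:decay}
For each $l\ge2$ there is a subset of $(0,1)^l$ of Hausdorff dimension zero with the following property. If the ratio vector of a self-similar measure $\mu$ with $l$ maps lies outside it, and $\mu$ is not a point mass, then $\widehat\mu(\xi)=O(|\xi|^{-\sigma})$ for some $\sigma>0$.
\end{theorem}

The last result is the part of the inverse theorem \cite[Theorem 2.1]{Sh19} that we need, rescaled to the integers.

\begin{theorem}[Shmerkin]\label{thm:inverse}
Given $\eps>0$ and $D_0$, there are an integer $D\ge D_0$ and $\beta'>0$ such that the following holds for large $\ell$. Let $\mu,\zeta$ be probability measures on $\{0,\dots,2^{\ell D}-1\}$ with $\|\mu*\zeta\|_2\ge2^{-\beta'\ell D}\|\mu\|_2$. Then there are a non-empty set $A\subset\operatorname{supp}\mu$ and a set $B$ with $\zeta(B)\ge2^{-\eps\ell D}$ such that, after translating $A$ and $B$, each $0\le j<\ell$ satisfies one of the following. Here a $j$-interval is a dyadic interval of length $2^{(\ell-j)D}$.
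\begin{enumerate}
\item[(a)] Every $j$-interval contains at most one $(j+1)$-interval meeting $B$.
\item[(b)] Every $j$-interval meeting $A$ contains at least $2^{(1-\eps)D}$ $(j+1)$-intervals meeting $A$.
\end{enumerate}
\end{theorem}

\section{Tangencies}\label{sec:tan}

In this section we show that, for most $z$, only a small part of the graphs of the $\pi_u$ passing near a given point can have the same slope.

\begin{definition}
An \emph{$(N,n,\Delta)$-bundle} at $(z,\p)$ is a set of words $A$ with $w(A)\ge\Delta^{-1}$ such that, for all $u,v\in A$ and $0\le i\le N$,
\[
\Delta^{-1}\le2^n\lam_u\le\Delta,\qquad|\pi_u^{(i)}(z)-\pi_v^{(i)}(z)|\le\Delta2^{-n}.
\]
\end{definition}

\begin{proposition}\label{prop:tan}
There is $\eps_1\in(0,1)$ such that the following holds for all large $m$ and every family $\A$. The set of $z$ such that, for some $\p$, the family $\A$ is $2^{\eps_1m}$-tame and contains a $(1,m,2^{\eps_1m})$-bundle has measure at most $2^{-\eps_1m}$.
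\end{proposition}

\begin{proof}
We prove the same statement for $(N,m,2^{\eps_Nm})$-bundles, with a suitable $\eps_N>0$ in place of $\eps_1$, by downward induction from $N=N_0$ to $N=1$. Call an $(N,n,\Delta)$-bundle with $\Delta\la1$ a bundle of \emph{order} $N$ and \emph{scale} $n$. Suppose that the statement fails for $N$. Along a sequence $m\to\infty$ there are then families $\A$ and sets $Z$ of measure $\ga1$ such that, at each $z\in Z$, the family is $2^{o(m)}$-tame and contains a bundle of order $N$ and scale $m$. We discard words longer than $C_*m$, and take $\p$ independent of $z$ by Remark \ref{rem:freeze}.

We first record how bundles can be cut. Let $A\subset\A$ be a bundle of order $0$ and scale $n$, and let $n-n'$ be at least a fixed positive multiple of $m$. For $u\in\W_{n'}$ put $A_u=\{v:uv\in A\}$. By \eqref{eq:cell}, each $A_u$ has weight $\la1$, and so does $\{u:A_u\ne\emptyset\}$. Using $w(A)=\sum w_uw(A_u)$ and \eqref{eq:der}, we obtain the following.
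\begin{enumerate}
\item[(a)] The words $u$ with $w(A_u)\ga1$ have total weight $\ga1$.
\item[(b)] If $A$ has order $N$, each such $A_u$ is a bundle of order $N$ and scale $n-n'$.
\item[(c)] Suppose that, for each $i\le N'$, the numbers $\pi_v^{(i)}$, $v\in A$, differ by $\la2^{-n'}$. Then the prefixes of $A$ in $\W_{n'}$ form a bundle of order $N'$ and scale $n'$.
\end{enumerate}

If $N=N_0$, then Lemma \ref{lem:sep}(i) and \eqref{eq:der} show that all words of a bundle of order $N$ and scale $m$ have the same prefix in $\W_{m/2}$. Its weight is $\la2^{-\eta m/2}$ by \eqref{eq:T1}, contradicting (a).

Now let $1\le N<N_0$. Choose an integer $h\ge2$ with $(h+2)2^{-h}<\eta c_*$, and put $m'=\lfloor2^{-h}m\rfloor$. Remove from $Z$ the exceptional set of the induction hypothesis at scale $m'$, and that of Lemma \ref{lem:sep}(ii) with $n=C_*c_*m$. Both are exponentially small.

\emph{A large set of points carrying bundles.} For $z\in Z$, take its bundle $A$ and a point $x\in\{\pi_v:v\in A\}$. Apply (a) and (b) with $n'=c_*m$. By \eqref{eq:T1} we get $\ga2^{\eta c_*m}$ prefixes $u$, and we may assume that they have the same length and ratio. The points $y=g_u^{-1}x$ are then $2^{-m/2}$-separated. Let $P$ be the bounded set of all points $e=(z,y)$ obtained in this way, and let $|P|_n$ be the number of grid squares of side $2^{-n}$ that it meets. Then
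\begin{equation}\label{eq:many}
|P|_{m/2}\ga2^{m/2+\eta c_*m}.
\end{equation}
By (c), and because $N\ge1$, each $e=(z,y)\in P$ has a slope $\theta(e)=O(1)$ and, for every $n\le m/2$, a bundle $A_n(e)$ of order $N$ and scale $n$, with
\[
|\pi_v(z)-y|+|\pi_v'(z)-\theta(e)|\la2^{-n}\qquad(v\in A_n(e)).
\]

\emph{An upper bound.} We claim that
\begin{equation}\label{eq:double}
|P|_{2n}\la2^{n+m'}|P|_n\qquad(m'\le n\le m/4).
\end{equation}
Fix a square of side $2^{-n}$ and a point $(z_0,y_0)$ of $P$ in it. By \eqref{eq:cell} at $z_0$, the union of the bundles $A_n(e)$ over all $e$ in the square has weight $\la1$. Two of these bundles can intersect only if their slopes differ by $\la2^{-n}$. The slopes therefore lie in $\la1$ intervals of length $2^{-n}$.

Fix one such interval and a number $\theta$ in it. Divide the corresponding points into $O(2^n)$ groups, according to the value of $y-\theta(z-z_0)$ up to $2^{-2n}$. Within one group, Taylor's formula shows that the numbers $\pi_v(z_0)$, for $v\in\bigcup_eA_{2n}(e)$, differ by $\la2^{-2n}$. So this union also has weight $\la1$.

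Suppose that two points $e,e'$ of the group have $|z-z'|\ge2^{m'-2n}$, and that $A_{2n}(e)\cap A_{2n}(e')$ has weight $\ga1$. For $u,v$ in the intersection, $|(\pi_u-\pi_v)^{(N)}|\la2^{-2n}$ at both $z$ and $z'$. The mean value theorem gives
\[
|(\pi_u-\pi_v)^{(N+1)}(z)|\la2^{-m'}+2^{-n}\la2^{-m'}.
\]
By (c), there is a bundle of order $N+1$ and scale $m'$ at $z$, which we have excluded. On the other hand, by the Cauchy--Schwarz inequality, among $2\Delta^4$ or more sets of weight at least $\Delta^{-1}$ inside a set of weight $\Delta$, two intersect in weight at least $\frac12\Delta^{-3}$. Hence the group has only $\la1$ points with $2^{m'-2n}$-separated first coordinates, and it meets $\la2^{m'}$ squares of side $2^{-2n}$. This proves \eqref{eq:double}.

Start from $|P|_n=O(2^{2n})$ at $n=2^{-h}m$ and iterate \eqref{eq:double}. This gives $|P|_{m/2}\la2^{m/2+(h+2)2^{-h}m}$, contradicting \eqref{eq:many}.
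\end{proof}

\section{Typical words and flattening}\label{sec:flat}

\subsection{Two sequences of families}

For part (ii) of Theorem \ref{thm:main} we use all words. For part (i) we must discard atypical words, in a way that preserves Fourier decay.

Call a letter $b\in\Gamma=\{1,\dots,k\}^r$ \emph{marked} if it begins with $12$ or $21$, and \emph{flipped} if it begins with $21$. Let $\bar b$ be obtained by replacing an initial $21$ by $12$, and define the \emph{reduction} $\bar u$ of a word or sequence letter by letter. Reduction preserves $p_u$ and $\lam_u$, and
\begin{equation}\label{eq:flip}
\pi_u=\pi_{\bar u}+\tau\sum_{n:\,u_n\text{ flipped}}\lam_{u_1\cdots u_{n-1}},\qquad\tau=g_2g_1(0)-g_1g_2(0).
\end{equation}
Since $t_1\ne t_2$, the number $\tau$ vanishes for at most one $z$. Let $\PP$ be the Bernoulli measure on $\Gamma^{\mathbb N}$ given by $\p$. Given the reduced sequence, the marked letters are flipped independently with probability $1/2$.

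For a reduced word $v$ put $\bar p_v=\sum_{\bar u=v}p_u$. Let $\NN_m(\p,\kappa)$ be the family of words $u$ of length at most $C_*m$ with the following property. For every subword $u'$ of $\bar u$ and every reduced $v$ with $1\le|v|\le1/\kappa$, the number of occurrences of $v$ in $u'$ differs from $\bar p_v|u'|$ by at most $\kappa m$.

We treat two cases together.
\begin{enumerate}
\item[(A)] $s(\lam,\p)>1+\eta$ and $r(H(\p)-\chi)>\log(4(r+1)^k)$. Here $\A_m(\kappa)=\NN_m(\p,\kappa)$.
\item[(B)] $p_i\le\lam_i^{1+\eta}$ for all $i$. Here $\A_m(\kappa)$ consists of all words of length at most $C_*m$.
\end{enumerate}
For suitable $\eta$ and $r$, the hypotheses of Theorem \ref{thm:main}(i) and (ii) put us in cases (A) and (B), respectively. In both cases, membership in $\A_m(\kappa)$ depends only on the reduction, and $\A_m(\kappa)$ increases with $\kappa$. For $m'\le m$,
\begin{equation}\label{eq:nest}
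u\in\A_m(\kappa),\quad|u|\le C_*m'\quad\Longrightarrow\quad u\in\A_{m'}(\kappa m/m').
\end{equation}
By Hoeffding's inequality, applied to residue classes of positions, and a union bound over subwords, there is $c(\kappa)>0$ such that
\begin{equation}\label{eq:LD}
\PP(u_1\cdots u_n\notin\A_m(\kappa))=O_\kappa(2^{-c(\kappa)m})\qquad(n\le C_*m).
\end{equation}

\begin{remark}\label{rem:BC}
For every $(\p,\kappa)$ there is a rational pair $(\p',\kappa')$ with
\[
\NN_m(\p,\kappa/3)\subset\NN_m(\p',\kappa')\subset\NN_m(\p,\kappa)\quad\text{for all }m.
\]
Tameness and all the other upper bounds that we use pass to subfamilies. Thus the Borel--Cantelli lemma has to be applied only to countably many sequences of families, at the cost of decreasing $\kappa$. The null sets below are therefore independent of $\p$.
\end{remark}

\begin{lemma}\label{lem:tame}
For almost every $z$, every $\p$ in case \textup{(A)} or \textup{(B)}, and every $\eps>0$, there is $\kappa>0$ such that, for all large integers $m$, the family $\A_m(\kappa)$ is $2^{\eps m}$-tame and contains no $(1,m,2^{\eps_1m})$-bundle.
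\end{lemma}

\begin{proof}
By Proposition \ref{prop:tan} and Remark \ref{rem:BC}, it suffices to prove tameness. Condition \eqref{eq:T1} is clear in case (B). In case (A), the letter frequencies give $p_u/\lam_u^{1+\eta}\le2^{O(\kappa m)}$.

For \eqref{eq:T2}, we claim that for large $N$ there is a set $G\subset\Gamma^N$, defined in terms of reductions and of probability at least $1-\eps$, such that
\begin{equation}\label{eq:G}
w(\{u\in G:x\in I_u\})\le2^{\eps N}\quad\text{for all }x.
\end{equation}
In case (B) we take $G=\Gamma^N$, and apply Theorem \ref{thm:frost} to each of the polynomially many values of $\lam_u$.

In case (A), label each $b\in\Gamma$ by its symbol counts and by whether it is marked. There are at most $2(r+1)^k$ labels, and the label determines $\lam_b$. The conditional entropy of $\bar b$ given the label is at least $rH(\p)-\log(4(r+1)^k)>r\chi$. So Theorem \ref{thm:model} applies to the maps $g_{\bar b}$. Put $u$ in $G$ if a random word $v$, conditioned to have the same labels as $u$, satisfies $|\pi_{\bar v}-\pi_{\bar u}|\le2\lam_u$ with probability at most $2^{\eps N}\lam_u$. Since the exact dimension is $1$, the probability of $G$ tends to $1$. Once the labels and the flipped positions are fixed, $\pi_u-\pi_{\bar u}$ is constant by \eqref{eq:flip}. Summing over these data gives \eqref{eq:G}.

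Now take $N>1/\eps$ and then $\kappa$ small. A word of $\A_m(\kappa)$ has $O(\eps m)$ subwords of length $N$ outside $G$, counted by position. So for some offset it splits into two short end pieces and blocks of length $N$, of which $O(\eps m/N)$ are outside $G$. Fix the length, the offset and the positions of these blocks, in $2^{O(m/N)}$ ways. If $x\in I_{uv}$, then $x\in I_u$ and $g_u^{-1}x\in I_v$, so we can sum the weights block by block. A block in $G$ contributes a factor at most $2^{\eps N}$, and any other piece a factor $2^{O(N)}$. The total is $2^{O(\eps m)}$, and $\eps$ was arbitrary.
\end{proof}

\subsection{Flattening by the slopes}

For a finite measure $\zeta$ on $\R$, an integer $L$ and $\alpha\in(0,1/3)$, define
\[
\|\zeta\|_{L,\alpha}=\sup\frac1{\sqrt{|F||F'|}}\sum_{i\in F,\ i'\in F'}\zeta\bigl(c+i-i'+[0,1)\bigr).
\]
The supremum is over $c\in\R$ and non-empty sets $F,F'\subset\{0,\dots,2^L-1\}$ with at most $2^{(1-\alpha)L}$ elements each. This quantity is monotone, subadditive and translation invariant in $\zeta$. Moving each piece of mass by at most $R\ge1$ increases it by a factor $O(R)$.

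A family $\A$ is \emph{$(L,\alpha,\beta)$-flattening} at $(z,\p)$ if
\begin{equation}\label{eq:flat}
\Bigl\|\sum_{u\in\A\cap\W_L:\ x\in I_u}w_u\delta_{d\pi_u'}\Bigr\|_{L,\alpha}\le2^{-\beta L}
\end{equation}
for all $x\in\R$ and all real $d$ with $2^L/L\le|d|\le L2^L$.

\begin{proposition}\label{prop:flat}
For almost every $z$, every $\p$ in case \textup{(A)} or \textup{(B)}, and every $\alpha\in(0,1/3)$, there are $\beta,\kappa>0$ such that $\A_L(\kappa)$ is $(L,\alpha,\beta)$-flattening for all large $L$.
\end{proposition}

\begin{proof}
Put $\eps=\eps_1\alpha/20$. By Lemma \ref{lem:tame} and \eqref{eq:LD}, there are $\kappa_0,D_0$ such that, for $D\ge D_0$, the family $\A_D(\kappa_0)$ is $2^{\eps D}$-tame, contains no $(1,D,2^{\eps_1D})$-bundle, and contains a random word of length $C_*D$ with probability at least $1-D^{-2}$. We also take $D_0$ large in terms of $\eps$. Let $D,\beta'$ be given by Theorem \ref{thm:inverse}, and put $\beta=\min(\beta'/2,\eps)$.

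Call the words of $\A_D(\kappa_0)$ \emph{good}. Choose $\kappa$ so small that, for large $L$, the family $\A_L(\kappa)$ is $2^{\beta L}$-tame and each of its words has only $O(L/D^2)$ subwords of length $C_*D$ that are not good, counted by position.

Suppose that \eqref{eq:flat} fails for some $x,d$, as witnessed by $c,F,F'$. For integers $|i|<2^L$, let $\zeta(i)$ be the weight of the words in \eqref{eq:flat} with $\lfloor d\pi_u'-c\rfloor=i$. Then $\|\zeta*1_{F'}\|_2\ge2^{-\beta L}\|1_{F'}\|_2$, and the mass of $\zeta$ lies between $2^{-\beta L}$ and $2^{\beta L}$. Apply Theorem \ref{thm:inverse} to the normalizations of $1_{F'}$ and a translate of $\zeta$, with $\ell=\lceil(L+1)/D\rceil$. We get a set $B$ with
\begin{equation}\label{eq:Blarge}
\zeta(B)\ge2^{-3\eps L}.
\end{equation}
Since $|A|\le2^{(1-\alpha)L}$, alternative (a) holds for at least $\alpha\ell/2$ values of $j$.

We now bound $\zeta(B)$ from above. Put $n_j=\log|d|-(\ell-j)D$, so that a $j$-interval corresponds to an interval of slopes of length $2^{-n_j}$. Cut each word $u$ counted by $\zeta(B)$ at its prefixes in $\W_{n_j}$, for $0\le n_j\le L-\sqrt L$. This gives two end pieces of length $O(\sqrt L)$, and $\ell-O(\sqrt L)$ blocks with ratios $\asymp2^{-D}$. Only $O(L/D^2)$ blocks are not good. We fix their positions, in at most $2^\ell$ ways, and sum the weights block by block. A good block contributes a factor at most $2^{\eps D}$, and any other block a factor $2^{O(D)}$.

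There is a better bound for a good block $b$ at a level $j$ satisfying (a). Write $u=vbv'$ with $v\in\W_{n_j}$. Since $x\in I_u$, \eqref{eq:der} gives
\[
\pi_u'=\pi_v'+\lam_v'\,g_v^{-1}x+\lam_v\bigl(\pi_b'+O(D2^{-D})\bigr)+O(L2^{-L}),
\]
and the last error is smaller than $2^{-n_{j+1}}$. For fixed $v$, the number $d\pi_u'-c$ lies in one of $O(1)$ $j$-intervals. By (a), $\pi_b'$ is then confined to $O(1)$ intervals of length $O(D2^{-D})$. Also $g_v^{-1}x\in I_b$. As the good words contain no bundle, the possible $b$ have weight $O(2^{-\eps_1D})$. Altogether,
\[
\log\zeta(B)\le\bigl(\eps-\eps_1\alpha/2+O(1/D)+o(1)\bigr)L\le-8\eps L,
\]
contradicting \eqref{eq:Blarge}.
\end{proof}

\section{An incidence estimate}\label{sec:inc}

This section does not involve self-similarity. Its result says that, if the slopes flatten at every scale, then locally sparse collections of very rich tubes carry few incidences.

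\begin{proposition}\label{prop:inc}
Let $\alpha\in(0,1/3)$ and $\beta\in(0,1)$, and put $\eps=\min(\alpha,\beta)/10$ and $C_1=6+4/\beta$. For every $K'\ge1$, the following holds when $L$ is large and $a\le K'L$.

Let $P\subset[0,2^a)\times\R$ be a finite $1$-separated set. Let $V$ be a finite set with masses $m_v>0$, $\sum m_v\le1$, and slopes $|\theta_v|\le L$. For $e=(X,Y)$ write $y_v(e)=Y-\theta_vX$. Let $F_v\subset\Z$ be finite sets with at most $2^{(1-2\alpha)L}$ elements in each interval of length $2^L$. Suppose that, for all integers $L\le b\le a-L$,
\begin{equation}\label{eq:hyp}
\sum_\Theta\Phi_\Theta\le2^{-\beta L},\qquad\text{where}\quad\Phi_\Theta=\sup_{2^{b-2}\le|d|\le2^{b+1}}\Bigl\|\sum_{\theta_v\in\Theta}m_v\delta_{d\theta_v}\Bigr\|_{L,\alpha}
\end{equation}
and $\Theta$ runs over the dyadic intervals of length $2^{L-b}$. Then
\[
\sum_vm_v\,|\{e\in P:\lfloor y_v(e)\rfloor\in F_v\}|\le2^{C_1L}\sum_vm_v|F_v|+2^{-\eps L}|P|.
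\]
\end{proposition}

\begin{proof}
Here $\la$ hides factors $2^{o(L)}$. An \emph{incidence} is a pair $(e,v)$ with $\lfloor y_v(e)\rfloor\in F_v$, and it has mass $m_v$. Let $\I_0$ consist of the incidences for which more than $2^{C_1L}$ points of $P$ share the value $\lfloor y_v(e)\rfloor$. The others have mass at most $2^{C_1L}\sum m_v|F_v|$. We assume that the mass $W$ of $\I_0$ exceeds $2^{-\eps L}|P|$, and derive a contradiction.

\emph{Step 1: regularization.} A \emph{thin $b$-tube} is a class of incidences with the same $v$, $\lfloor X/2^b\rfloor$ and $\lfloor y_v\rfloor$. A \emph{thick $b$-tube} is defined in the same way, with $\lfloor y_v/2^L\rfloor$ in place of $\lfloor y_v\rfloor$.

Consider the multiples $b$ of $\lceil\sqrt L\rceil$, from $0$ to the first one exceeding $a$. Classify the incidences in $\I_0$ by the sizes in $\I_0$ of their thin and thick $b$-tubes, up to factors of $2$. There are at most $T=2^{L^{2/3}}$ classes, and we keep one of mass at least $W/T$. Write $m(\Theta)=\sum_{\theta_v\in\Theta}m_v$, and repeat the following deletions for as long as possible.
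\begin{itemize}
\item Delete any of these tubes that retains less than a fraction $T^{-2}$ of its incidences in $\I_0$.
\item For $e\in P$ and a dyadic interval $\Theta$ of length in $[2^{-a},1]$, delete the incidences $(e,v)$ with $\theta_v\in\Theta$ if their remaining mass is below $2^{-\eps L}T^{-2}m(\Theta)$.
\end{itemize}
The total mass deleted is $O(LW/T^2)$. So the remaining set $\I$ has mass $\ga2^{-\eps L}|P|$. From now on, incidences and tubes are taken in $\I$.

There are numbers $n_b,N_b$ such that all non-empty thin $b$-tubes have size $\approx n_b$, and all non-empty thick $b$-tubes have size $\approx N_b$. This holds for every integer $b\ge0$, since rounding $b$ costs a factor $2^{O(\sqrt L)}$. We have $n_0\la1$, $n_b\la n_{b+L}\la2^Ln_b$, and $n_b\ga2^{C_1L}$ for $b\ge a$. A non-empty thick $b$-tube contains $\approx R_b:=N_b/n_b$ non-empty thin ones. Hence
\begin{equation}\label{eq:R}
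1\la R_b\la R_{b'}\la2^L\qquad(b\le b').
\end{equation}
Let $P_\Theta$ be the set of points incident to some $v$ with $\theta_v\in\Theta$. By the second deletion rule and averaging, we have the following selection property:
\begin{equation}\label{eq:select}
\begin{gathered}
\text{for each }P'\subset P_\Theta,\text{ some }v\text{ with }\theta_v\in\Theta\\
\text{is incident to}\ga2^{-\eps L}|P'|\text{ points of }P'.
\end{gathered}
\end{equation}

\emph{Step 2: pairs at a given distance.} Fix an integer $L\le b\le a-L$. Let $S_b$ be the sum of $m_v$ over the triples $(v,e,e')$ for which $(e,v)$ and $(e',v)$ are incidences, $\lfloor y_v(e)\rfloor=\lfloor y_v(e')\rfloor$, and $2^{b-1}<|X-X'|\le2^b$. We claim that
\begin{equation}\label{eq:pairs}
S_b\la2^{(2\eps-\beta)L}\frac{N_b}{R_{b-L}}|P|.
\end{equation}

Fix a dyadic interval $\Theta=[\theta,\theta+2^{L-b})$, and put $y(e)=Y-\theta X$. Partition $P_\Theta$ into \emph{cells} according to $\lfloor X/2^{b-L}\rfloor$ and $\lfloor y/2^L\rfloor$. For a cell $Q$, let $f_Q(i)$ count its points with $\lfloor y\rfloor=i$. If $\theta_v\in\Theta$, then $y_v-y$ varies by at most $1$ in a column of width $2^{b-L}$. Apply \eqref{eq:select} first to the points of $Q$ with a given value of $\lfloor y\rfloor$, and then to a set containing one point for each value. This gives
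\[
\|f_Q\|_\infty\la2^{\eps L}n_{b-L},\qquad|\operatorname{supp}f_Q|\la2^{(1-2\alpha+\eps)L}.
\]
In particular, the support has at most $2^{(1-\alpha)L}$ elements.

Call $Q,Q'$ \emph{partners} if they contain the two points of a triple counted by $S_b$ with $\theta_v\in\Theta$. For any $v$ with $\theta_v\in\Theta$, the partners of $Q$ meet $O(1)$ thick $b$-tubes of $v$. These contain $\la N_b/N_{b-L}$ non-empty thick $(b-L)$-tubes, each of which meets $O(1)$ cells. Applying \eqref{eq:select} to one point from each partner, we see that $Q$ has $\la2^{\eps L}N_b/N_{b-L}$ partners.

For partners $Q,Q'$, let $d$ be the difference of the left endpoints of their columns. Then $2^{b-2}\le|d|\le2^{b+1}$, and every triple with $e\in Q$, $e'\in Q'$ and $\theta_v\in\Theta$ satisfies
\[
\bigl|\lfloor y(e)\rfloor-\lfloor y(e')\rfloor-d(\theta_v-\theta)\bigr|\le3.
\]
Write $f_Q=\sum_{l\ge1}1_{\{f_Q\ge l\}}$, and note that $\sum_l|\{f_Q\ge l\}|^{1/2}\le(\|f_Q\|_\infty|Q|)^{1/2}$. By the definition of $\Phi_\Theta$, these triples have mass
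\[
\la\Phi_\Theta\,2^{\eps L}n_{b-L}\sqrt{|Q||Q'|}\le\Phi_\Theta\,2^{\eps L}n_{b-L}(|Q|+|Q'|).
\]
Summing over partners and then over $\Theta$ proves \eqref{eq:pairs}.

\emph{Step 3: too much growth.} Call an integer $2\le j\le a/L-1$ \emph{branching} if $n_{jL}\ge2^{L/K'}n_{(j-1)L}$. The other $j$ in this range together increase $n_b$ by a factor at most $2^L$, and the two ends of the range by a factor $\la2^{3L}$. So at least $C_1-5$ values of $j$ are branching.

For such a $j$, most pairs in each thin $jL$-tube have horizontal distance greater than $2^{(j-1)L}$. Hence $S_b\ga2^{-\eps L}n_b|P|$ for some $(j-1)L<b\le jL$. By \eqref{eq:pairs}, $R_b\ga2^{(\beta-3\eps)L}R_{b-L}$, and so
\[
R_{jL}\ga2^{\beta L/2}R_{(j-2)L}.
\]
At least half of the branching $j$ have the same parity. Multiplying their inequalities and using \eqref{eq:R}, we get $(C_1-5)\beta/4\le1+o(1)$. This contradicts the choice of $C_1$.
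\end{proof}

\section{Estimates below the scale of the cylinders}\label{sec:fine}

\begin{proposition}\label{prop:fine}
Given $\alpha\in(0,1/3)$ and $\beta\in(0,1)$, there are an integer $K\ge2$ and $\eps>0$ such that the following holds for large $L$. Let $\A$ be a family of words of length at most $C_*KL$. For $z$ outside a set of measure $2^{-\eps L}$, and every $\p$ for which $\A$ is $2^{\eps L}$-tame and $(L,\alpha,\beta)$-flattening,
\[
\sup_x\,w\bigl(\{u\in\A:\lam_u\le2^{-KL},\ |g_u^{-1}x|\le2^{-L}\}\bigr)\le2^{-(1-3\alpha)L}.
\]
\end{proposition}

\begin{proof}
Let $\eps_0,C_1$ be the constants of Proposition \ref{prop:inc} for $\alpha$ and $\beta/2$. Choose an integer $h$ with
\begin{equation}\label{eq:h}
2^{-h}\bigl(h(C_1+2)+4\bigr)<\eta c_*,
\end{equation}
and put $K=2^{(h+2)\lceil2/\eps_0\rceil}$. Suppose that no $\eps$ works. Along a sequence $L\to\infty$ there are then families $\A$ and sets $Z$ of measure $\ga1$ on which the conclusion fails, although $\A$ is flattening and $\Delta$-tame with $\Delta\la1$. By Remark \ref{rem:freeze}, we take $\p$ constant on $Z$. Constants may now depend on $K$.

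\emph{Step 1: a stable range of scales.} Let $M_n(z)$ be the supremum in the statement, with $\lam_u\le2^{-n}$ in place of $\lam_u\le2^{-KL}$. It is non-increasing in $n$, and $2^{-(1-3\alpha)L}\la M_{KL}(z)\le M_L(z)\la1$. So there is an integer $n_*$ with $L\le n_*\le2^{-h-2}KL$ and
\[
M_{n_*}(z)\le2^{\eps_0L/2}M_{2^{h+2}n_*}(z).
\]
Passing to a subset of $Z$, we may assume that $n_*$ is constant and that $M_{2^{h+2}n_*}(z)\asymp M$, for a number $M\ga2^{-(1-3\alpha)L}$.

Call $(z,x)$ \emph{$n$-heavy} if $z\in Z$ and
\[
w(\{u\in\A:\lam_u\asymp2^{-n},\ |g_u^{-1}x|\le2^{-L}\})\ga M.
\]
The implicit factors will be relaxed at each of the boundedly many steps below. Heavy points satisfy $|x|\le1/2$. After shrinking $Z$ again, there is $n_0$ with $2^{h+2}n_*\le n_0=O(L)$ such that an $n_0$-heavy point lies above every $z\in Z$.

Suppose that $(z,x)$ is $n$-heavy and $n-a\ge2n_*$, and split its words at their prefixes $v\in\W_a$. These prefixes have total weight $\la1$. The continuations of each have weight at most $M_{n_*}(z)\la2^{\eps_0L/2}M$. Consequently,
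\begin{equation}\label{eq:prefix}
w(\{v\in\A\cap\W_a:(z,g_v^{-1}x)\text{ is }(n-a)\text{-heavy}\})\ga2^{-\eps_0L/2}.
\end{equation}

\emph{Step 2: many heavy points.} Put $n_1=(1-c_*)n_0$ and $n_{i+1}=n_i/2$ for $1\le i\le h$, so that $n_{h+1}\ge2n_*$. Let $\rho_i=2^{-n_i-L}$, and let $T_i$ be the number of grid squares of side $\rho_i$ containing an $n_i$-heavy point.

Apply \eqref{eq:prefix} with $n=n_0$ and $a=c_*n_0$. By \eqref{eq:T1}, for each $z\in Z$ we obtain $\ga2^{\eta c_*n_0-L}$ prefixes $v$ with a common length and ratio. By Lemma \ref{lem:sep}(ii), the points $g_v^{-1}x$ are $2^{-n_0/2}$-separated for all but an exponentially small set of $z$. Since $Z$ has measure $\ga1$,
\begin{equation}\label{eq:start}
\rho_1T_1\ga2^{\eta c_*n_0-L}.
\end{equation}

\emph{Step 3: halving the scale.} We claim that
\begin{equation}\label{eq:halve}
\rho_{i+1}T_{i+1}\ga2^{-(C_1+2)L}\rho_iT_i\qquad(1\le i\le h).
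\end{equation}
Write $a=n_{i+1}$, $\rho=\rho_i$ and $\rho'=\rho_{i+1}$. Then $\rho'=2^a\rho$ and $(\rho')^2=2^{-L}\rho$. Choose a $\rho$-separated set $P$ of $n_i$-heavy points with $|P|\asymp T_i$. For $e\in P$, let $V(e)$ be the set of prefixes in \eqref{eq:prefix}, with $n=n_i$.

Fix a grid square $S$ of side $\rho'$ containing a point $(z_0,x_0)$ of $P$, and let $V=\bigcup_{e\in P\cap S}V(e)$. Unless $z$ is displayed, all quantities are now evaluated at $z_0$. For $v\in V$ we have $\lam_v\asymp2^{-a}$. We also have $x_0\in I_v$, since heavy points have $|x|\le1/2$ and $\rho'=2^{-a-L}$. So the masses $m_v=w_v/\Delta$ have sum $O(1)$, and we enlarge $\Delta$ so that the sum is at most $1$. Put $\theta_v=\pi_v'$. Translate and dilate $S$ onto $[0,2^a)^2$, define $y_v$ as in Proposition \ref{prop:inc}, and set
\[
F_v=\{\lfloor y_v(e)\rfloor:e\in P\cap S,\ v\in V(e)\}.
\]

We check the hypotheses of that proposition. For $e=(z,x)\in P\cap S$ and $v\in V(e)$, Taylor's formula and \eqref{eq:der} give
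\begin{equation}\label{eq:linear}
\frac{x-\pi_v(z)}{\lam_v(z)}=c_v+\frac\rho{\lam_v}\,y_v(e)+O(L\rho'),
\end{equation}
where $c_v$ does not depend on $e$ and $\rho/\lam_v\asymp\rho'$. The left side is the second coordinate of an $a$-heavy point in the column of $S$. Hence $|F_v|\la T(S)$, where $T(S)$ is the number of $\rho'$-squares in that column containing an $a$-heavy point.

A part of the column of height $\la2^{-a}$ contains only $\la1/M$ such squares. Indeed, each square requires words of weight $\ga M$, each word serves $O(1)$ squares, and by \eqref{eq:cell} the available words have weight $\la1$. By \eqref{eq:linear}, $F_v$ therefore has at most $2^{(1-2\alpha)L}$ elements in each interval of length $2^L$.

To verify \eqref{eq:hyp}, let $L\le b\le a-L$. Write $v\in V$ as $v_1v_2v_3$, with $v_1\in\W_{b-L}$ and $v_2\in\W_L$. By \eqref{eq:der} and $x_0\in I_v$,
\[
\theta_v=\pi_{v_1}'+\lam_{v_1}'\,g_{v_1}^{-1}x_0+\lam_{v_1}\pi_{v_2}'+O(L2^{-b}).
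\]
Fix $v_1$. The slopes then meet $O(1)$ dyadic intervals of length $2^{L-b}$. We have $g_{v_1}^{-1}x_0\in I_{v_2}$, and for fixed $v_2$ the possible $v_3$ have weight $\la1$. If $|d|\asymp2^b$, then $|d|\lam_{v_1}\asymp2^L$, so \eqref{eq:flat} gives
\[
\Bigl\|\sum_{v\in V:\ v\text{ begins with }v_1}m_v\delta_{d\theta_v}\Bigr\|_{L,\alpha}\la w_{v_1}2^{-\beta L}.
\]
Since $\sum w_{v_1}\la1$, condition \eqref{eq:hyp} holds with $\beta/2$.

Proposition \ref{prop:inc} and \eqref{eq:prefix} now yield
\[
2^{-\eps_0L/2}|P\cap S|\la2^{C_1L}T(S)+2^{-\eps_0L}|P\cap S|.
\]
The last term can be absorbed, so $|P\cap S|\la2^{(C_1+1)L}T(S)$. Each column contains $O(1/\rho')$ squares meeting $P$. Summing over $S$ gives $T_i\la2^{(C_1+1)L}T_{i+1}/\rho'$, which is \eqref{eq:halve}.

\emph{Step 4: conclusion.} Trivially $\rho_{h+1}T_{h+1}=O(2^{n_{h+1}+L})$. Together with \eqref{eq:start} and \eqref{eq:halve}, this gives
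\[
\eta c_*n_0\le2^{-h}n_0+\bigl(h(C_1+2)+3\bigr)L
\]
for large $L$. As $L\le2^{-h}n_0$, we have contradicted \eqref{eq:h}.
\end{proof}

\begin{corollary}\label{cor:fine}
For almost every $z$, every $\p$ in case \textup{(A)} or \textup{(B)}, and every $\alpha>0$, there are $K\ge2$ and $\kappa>0$ such that, for all large $L$,
\[
\sum_{\substack{u\in\A_{KL}(\kappa):\ \lam_u=\varrho\\|\pi_u-x|\le R}}p_u\le2^{\alpha L+1}R\qquad(x\in\R,\ \ \varrho\le2^{-KL},\ \ R\ge2^{-L}\varrho).
\]
\end{corollary}

\begin{proof}
Take a rational $0<\alpha'<\min(\alpha,1)/3$, and a rational $\beta$ given for it by Proposition \ref{prop:flat}. Let $K,\eps$ be given by Proposition \ref{prop:fine}. By Lemma \ref{lem:tame} and \eqref{eq:nest}, for small $\kappa$ and large $L$ the family $\A_{KL}(\kappa)$ is $2^{\eps L}$-tame and $(L,\alpha',\beta)$-flattening. Proposition \ref{prop:fine}, the Borel--Cantelli lemma and Remark \ref{rem:BC} give the bound $2^{\alpha L}R$ for $R=2^{-L}\varrho$. Larger intervals are covered by intervals of this size.
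\end{proof}

\section{Continuity of the densities}\label{sec:end}

We now prove Theorem \ref{thm:main}. Let $\Pi:\Gamma^{\mathbb N}\to\R$ be the coding map, so that $\nu=\Pi\PP$. For an event $\Omega\subset\Gamma^{\mathbb N}$ write $\nu_\Omega=\Pi(\PP|_\Omega)$, without normalizing. We use the convention $\widehat\mu(\xi)=\int e^{-2\pi i\xi x}\,d\mu(x)$.

\begin{lemma}\label{lem:decay}
For almost every $z$ and every $\p$, there are $C>0$ and $\sigma\in(0,1)$ such that $|\widehat{\nu_\Omega}(\xi)|\le C|\xi|^{-\sigma}$ for all events $\Omega$ depending only on the reduced sequence.
\end{lemma}

\begin{proof}
Condition on the reduced sequence. By \eqref{eq:flip} and the Cauchy--Schwarz inequality,
\[
|\widehat{\nu_\Omega}(\xi)|^2\le\EE\prod_{n:\,u_n\text{ marked}}\cos^2(\pi\xi\tau\lam_{u_1\cdots u_{n-1}}).
\]
The right side is the Fourier transform of a self-similar measure. An unmarked letter $b$ contributes the map $\lam_bx$ with weight $p_b$. A marked letter contributes $\lam_bx-\tau$, $\lam_bx$ and $\lam_bx+\tau$, with weights $p_b/4$, $p_b/2$ and $p_b/4$. The ratio vector of this system is a bi-Lipschitz function of $z\in J$, and $\tau\ne0$ for all but one $z$. Theorem \ref{thm:decay} applies.
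\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $z$ outside the null sets of Corollary \ref{cor:fine} and Lemma \ref{lem:decay}, and $\p$ in case (A) or (B). Let $\psi$ be a Schwartz function generating a Littlewood--Paley decomposition, with $\widehat\psi$ supported in $1/2\le|\xi|\le2$. Let $\phi$ be a Schwartz function with $\phi*\psi=\psi$. For real $n$ put $\psi_n(x)=2^n\psi(2^nx)$, and define $\phi_n$ likewise.

Call $\Omega$ an \emph{$(n,\vartheta)$-event} if there is a partition of $\mathbb N$ into consecutive finite segments such that:
\begin{itemize}
\item $\Omega$ is defined by a separate condition on the reduced word in each segment;
\item the segments meeting $[1,C_*n]$ have length at most $\vartheta n$;
\item all prefixes of length at most $C_*n$ of sequences in $\Omega$ belong to $\A_n(\vartheta)$.
\end{itemize}

\emph{A decomposition.} Given $\alpha>0$, take $K,\kappa$ from Corollary \ref{cor:fine}, and put $L=\lfloor n/(K+1)\rfloor$. Let $\Omega$ be an $(n,\vartheta)$-event, with $n$ large and $\vartheta$ small in terms of $K,\kappa$. Cut each sequence in $\Omega$ at the first end of a segment where the prefix $u$ has $\lam_u\le2^{L-n}$. One segment changes $\log\lam_u$ by $O(\vartheta n)$, so
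\[
2^{L/2}\le2^n\lam_u\le2^L.
\]
In particular $\lam_u\le2^{-KL}$, and $u\in\A_{KL}(\kappa)$ by \eqref{eq:nest}. The condition on the rest of the sequence depends only on $|u|$. Grouping the prefixes by length and ratio, we obtain
\begin{equation}\label{eq:decomp}
\nu_\Omega=\sum_j\mu_j*(\varrho_j\cdot\nu_{\Omega_j}),\qquad\sup_x\mu_j(B(x,2^{-n}))\le2^{\alpha L+1-n}.
\end{equation}
There are $n^{O(1)}$ terms, each $\mu_j$ has mass at most $1$, and $n_j:=n+\log\varrho_j$ lies in $[L/2,L]$. By \eqref{eq:nest}, the tail event $\Omega_j$ is an $(n_j,\vartheta n/n_j)$-event.

\emph{Smoothness in $L^1$.} Use \eqref{eq:decomp} with $\alpha=\sigma/2$. Then $\|\mu_j*\psi_n\|_2=O(2^{\sigma L/4})$. By Lemma \ref{lem:decay}, the Fourier transform of $\varrho_j\cdot\nu_{\Omega_j}$ is $O(2^{-\sigma L/2})$ on the support of $\widehat{\psi_n}$. Plancherel's theorem gives $\|\nu_\Omega*\psi_n\|_2\le n^{O(1)}2^{-\sigma L/4}$. The measure $\nu_\Omega$ is supported in $[-1,1]$, and $\psi$ decays rapidly. So there are $\gamma_0,\vartheta_0>0$ such that
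\begin{equation}\label{eq:L1}
\|\nu_\Omega*\psi_n\|_1\le2^{-\gamma_0n}
\end{equation}
for all large $n$ and all $(n,\vartheta_0)$-events.

\emph{Smoothness in $L^\infty$.} Use \eqref{eq:decomp} again, now with $\alpha=\gamma_0/4$ and the corresponding $K$. Take $\vartheta=\vartheta_1$ so small that each $\Omega_j$ is an $(n_j,\vartheta_0)$-event. By Young's inequality and \eqref{eq:L1},
\[
\|\nu_\Omega*\psi_n\|_\infty\le\sum_j\|\mu_j*\phi_n\|_\infty\,\|\nu_{\Omega_j}*\psi_{n_j}\|_1\le n^{O(1)}2^{\gamma_0L/4}2^{-\gamma_0L/2}\le2^{-\gamma n}
\]
for some $\gamma\in(0,1)$ and all large $n$. Hence, if $\Omega$ is an $(n,\vartheta_1)$-event for all large $n$, then $\nu_\Omega$ has a density in $C^\gamma(\R)$.

In case (B), the whole space is such an event, with segments of length one. This proves (ii).

In case (A), let $\kappa'=\min(\vartheta_1,1)/(4C_*)$ and $l_i=\lceil(1+\kappa')^i\rceil$. For large $j$, let $\Omega^{(j)}$ be the event that, for every $i\ge j$, the word in positions $(l_i,l_{i+1}]$ lies in $\A_{l_{i+1}-l_i}(\kappa')$. These events increase with $j$, and their probabilities tend to $1$ by \eqref{eq:LD}.

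Fix $j$, and regard $[1,l_j]$ as one unconstrained segment. For large $n$, there are $O(\log n)$ segments meeting $[1,C_*n]$. Each has length at most $\vartheta_1n$, and their total length is at most $3C_*n$. In any subword of the first $C_*n$ letters, the number of occurrences of a reduced word of length at most $1/\vartheta_1$ therefore differs from its prescribed value by at most
\[
3C_*\kappa'n+O_j(\log n)\le\vartheta_1n.
\]
So $\Omega^{(j)}$ is an $(n,\vartheta_1)$-event for all large $n$, and $\nu_{\Omega^{(j)}}$ has a density $f_j\in C^\gamma(\R)$. The measures $\nu_{\Omega^{(j)}}$ increase to $\nu$, which proves (i).
\end{proof}

\end{document}
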